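\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\hdim}{\dim_{\mathsf H}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{$L^q$ dimensions, projections and slices of limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Patterson--Sullivan and Gibbs measures of convex cocompact Kleinian groups, in any dimension and for every $q>1$, we determine the smallest $L^q$ dimension of an image under a smooth submersion. Only mass near round spheres can cause a drop. For groups with algebraic entries we compute the largest dimension of a slice of the limit set by a $C^1$ submanifold: Furstenberg's slicing bound holds, except as forced by subgroups that preserve a sphere. We also prove preservation of $L^q$ dimensions and the slicing bound for a class of non-homogeneous self-similar measures in $\R^3$ with non-commuting rotations.
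\end{abstract}

\maketitle

\section{Introduction}

A smooth map from $\R^d$ to $\R^k$ cannot increase the dimension of a measure, nor make it larger than $k$. Marstrand's theorem says that a typical linear map causes no further loss of Hausdorff dimension. When the measure comes from a dynamical system, one hopes to treat every map, and to explain each exception by some algebraic structure.

For Hausdorff dimension this hope has largely been realized. Hochman and Shmerkin \cite{HS} and Falconer and Jin \cite{FJ} treated self-similar measures with dense rotations, and Bruce and Jin \cite{BrJ} treated self-conformal measures. See \cite{ARW,JS} for recent results on absolute continuity.

The $L^q$ dimensions are harder to control. Let $\D_t$ be the partition into dyadic cubes whose side lies in $(e^{-t}/2,e^{-t}]$. For a finite measure $\nu$ and $q>1$ put
\[
\tau(\nu,q)=\liminf_{t\to\infty}-\frac1t\log\sum_{Q\in\D_t}\nu(Q)^q,\qquad D_q(\nu)=\frac{\tau(\nu,q)}{q-1}.
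\]
Logarithms are natural. These quantities are sensitive to sets of exponentially small measure. As $q\to\infty$, the $L^q$ dimension of a projection controls the size of \emph{every} fibre. This is how $L^q$ dimensions enter the slicing problems of Furstenberg \cite{Fu}.

Nazarov, Peres and Shmerkin \cite{NPS} computed the $L^q$ dimensions, $1<q\le2$, of convolutions of Cantor measures. Galicer, Saglietti, Shmerkin and Yavicoli \cite{GSSY} did so for all projections of planar measures built from homogeneous similarities. They asked whether homogeneity can be removed, and noted that their method is confined to the plane. Shmerkin \cite{Sh} reached all $q>1$ and proved Furstenberg's intersection conjecture, which was settled independently by Wu \cite{Wu}; see also \cite{Au}. Corso and Shmerkin \cite{CS} extended the homogeneous theory to $\R^d$. Shmerkin and Usuki \cite{SU} treated non-homogeneous similarities of the line and the plane under Diophantine conditions. To our knowledge, formulas for the $L^q$ dimensions of all projections, and sharp bounds for all slices, have so far been restricted to similarities whose linear parts essentially commute.

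In this article we solve both problems for a basic non-linear and non-commutative class, the limit sets of convex cocompact Kleinian groups. The $L^q$ formula holds in all dimensions, with no separation, genericity or Diophantine hypothesis. For algebraic groups, the exceptions to Furstenberg's bound come exactly from subgroups that preserve a sphere. These are the subgroups that arise in the study of closed geodesic planes in hyperbolic manifolds \cite{MMO}. The method also applies to certain non-homogeneous self-similar measures in $\R^3$. We do not treat groups with cusps, or arbitrary self-similar systems.

The proof uses several known ideas. A large moment sum is converted into a stationary process, as in \cite{Fu,Wu,Au}. The entropy of this process splits into a transverse and a fibre part, as in \cite{LY,FH}. Growth of entropy under convolution then yields super-exponentially close coincidences. This follows Hochman \cite{Ho1,Ho2}, and is closest to the version for ergodic measures of Jordan and Rapaport \cite{JR}. At this point one would normally assume exponential separation. The main new step replaces that assumption by geometry. Coincidences would produce a M\"obius map, with a pole at controlled distance, that almost commutes with a linear projection. This is impossible unless the whole process lives on a sphere.

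\section{Main results}

\subsection{The model}

Let $d\ge2$, and let $\Gamma$ be a non-elementary convex cocompact group of M\"obius transformations of $\R^d\cup\{\infty\}$. We assume that its limit set $\Lambda$ is contained in $\R^d$. The critical exponent of a subgroup $\Gamma'$ is denoted $\delta(\Gamma')$, and $\delta=\delta(\Gamma)=\hdim\Lambda$.

We call a probability measure $\mu$ on $\Lambda$ \emph{regular} if for each $\gamma\in\Gamma$ there is a continuous function $J_\gamma>0$ on $\Lambda$ with $\mu(\gamma A)=\int_AJ_\gamma\,d\mu$ for all Borel sets $A$. The main example is the Patterson--Sullivan measure, for which $\mu(B(x,r))\asymp r^\delta$ when $x\in\Lambda$ and $r\le1$ \cite{Su}. The Patterson densities of H\"older potentials \cite{PPS} are also regular, and they are usually multifractal.

A \emph{sphere} is a round sphere, or an affine subspace together with $\infty$, of any dimension from $0$ to $d$. For a sphere $S$, let $\Gamma_S$ be its stabilizer in $\Gamma$, let $S^{(r)}$ be its Euclidean $r$-neighbourhood, and put
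\[
\beta(S)=\liminf_{r\to0}\frac{\log\mu(S^{(r)})}{\log r}\in[0,\infty].
\]

A \emph{$k$-projection}, $1\le k\le d$, consists of a compact set $Z\subset\Lambda$ and a $C^1$ submersion $F$ from a neighbourhood of $Z$ to $\R^k$. We write $F\mu$ for the image of $\mu|_Z$. Orthogonal projections, with $Z=\Lambda$, are the basic case.

\subsection{$L^q$ dimensions of projections}

\begin{theorem}\label{thm:main}
Let $\mu$ be regular and $q>1$. Then the infimum of $\tau(F\mu,q)$ over all $k$-projections equals
\[
\tau_k(q):=\min\Big\{\tau(\mu,q),\ \inf_S\big(q\,\beta(S)+(q-1)(k-\codim S)_+\big)\Big\},
\]
where $S$ ranges over all spheres. Moreover, given $\eps>0$, the bound
\[
\sum_{Q\in\D_t}F\mu(Q)^q\le e^{-(\tau_k(q)-\eps)t}
\]
holds for all large $t$, uniformly over $C^1$-compact families of submersions $F$ with $Z$ fixed.
\end{theorem}

The sphere of dimension $d$ contributes the term $k(q-1)$. Thus the expected value $\min(D_q(\mu),k)$ can fail only because of mass near a proper sphere.

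\begin{corollary}\label{cor:dense}
Suppose that $\Lambda$ is not contained in a proper sphere, and let $\mu$ be the Patterson--Sullivan measure. There is $q_0>1$ such that $D_q(F\mu)=\min(\delta,k)$ for all $q\in(1,q_0]$ and all $k$-projections with $\mu(Z)>0$.
\end{corollary}

\subsection{Slices of limit sets}

We say that $\Gamma$ is \emph{algebraic} if it is conjugate, in the Lorentz model $O(d+1,1)$, to a group of matrices with algebraic entries. For $d=2$ this includes all subgroups of $\mathrm{PSL}_2(\overline{\mathbb Q})$.

\begin{theorem}\label{thm:alg}
Let $\Gamma$ be algebraic.
\begin{enumerate}
\item[(i)] As $M$ ranges over the $C^1$ submanifolds of codimension $k$, $1\le k<d$,
\[
\sup_M\hdim(\Lambda\cap M)=\sup_S\big(\delta(\Gamma_S)-(k-\codim S)_+\big).
\]
The right side also bounds the upper box dimension of each compact subset of $\Lambda\cap M$.
\item[(ii)] For the Patterson--Sullivan measure and all $q>1$,
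\[
\tau_k(q)=\min\Big\{\delta(q-1),\ \inf_S\big(q(\delta-\delta(\Gamma_S))+(q-1)(k-\codim S)_+\big)\Big\}.
\]
\item[(iii)] Suppose that no non-elementary subgroup preserves a proper sphere. Then $D_q(F\mu)=\min(D_q(\mu),k)$ for every regular $\mu$, every $q>1$ and every $k$-projection with $Z=\Lambda$. Also $\hdim(\Lambda\cap M)\le(\delta-k)_+$ for every $M$ as in \textup{(i)}.
\end{enumerate}
\end{theorem}

For example, when $d=2$, the largest dimension of the intersection of $\Lambda$ with a $C^1$ curve is the maximum of $0$, $\delta-1$ and the supremum of the critical exponents of the Fuchsian subgroups of $\Gamma$.

\subsection{Self-similar measures}

\begin{theorem}\label{thm:ss}
Let $\Lambda\subset\R^3$ be the attractor of a strongly separated system $\{x\mapsto r_iO_ix+t_i\}$. Suppose that the $O_i\in SO(3)$ have algebraic entries and freely generate a free group. The ratios and translations are arbitrary. Then
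\[
D_q(F\mu)=\min(D_q(\mu),k)
\]
for every self-similar measure $\mu$ of the system with positive weights, every $q>1$ and every $k$-projection with $Z=\Lambda$. Every compact subset of the intersection of $\Lambda$ with a $C^1$ submanifold of codimension $k$ has upper box dimension at most $(\hdim\Lambda-k)_+$.
\end{theorem}

Density of the rotations would not be enough here; see Section \ref{sec:ex}.

\section{Some auxiliary results on entropy}

For a random vector $X$, let $[X]_t$ be the cube of $\D_t$ that contains it. Let $H(\nu,t)$ be the entropy of $\nu$ with respect to $\D_t$. We use the following standard facts, in which $\G$ is any $\sigma$-algebra and implied constants depend only on the dimension.

\begin{enumerate}
\item[(E1)] $H([X]_t\mid[X']_t)\lesssim1+\log(1+e^t\,\E|X-X'|)$. Translating $X$ by a $\G$-measurable vector, or scaling it by a $\G$-measurable factor comparable to $1$, changes $H([X]_t\mid\G)$ by $O(1)$.
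\item[(E2)] For integers $t_0\le t_1$ and $m\ge1$,
\[
H([X]_{t_1}\mid[X]_{t_0},\G)=\frac1m\sum_{t_0\le t<t_1}H([X]_{t+m}\mid[X]_t,\G)+O(m).
\]
\item[(E3)] (Kaimanovich--Vershik; see \cite[Section 4]{Ho1}.) For compactly supported probability measures $\theta,\nu$,
\[
H(\theta^{*J}*\nu,m)-H(\nu,m)\le J\big(H(\theta*\nu,m)-H(\nu,m)\big)+O_J(1).
\]
\end{enumerate}

Let $\xi$ be a random letter from a finite alphabet, and let $Y$ take values in a compact metric space. A \emph{predictor} is a continuous map $y\mapsto\varphi(\cdot\mid y)$ into the strictly positive probability vectors.

\begin{lemma}\label{lem:pred}
We have $H(\xi\mid Y)=\inf_\varphi\E[-\log\varphi(\xi\mid Y)]$. If the space is a countable product, it suffices to use predictors that depend on finitely many coordinates.
\end{lemma}

\begin{proof}
The inequality $\le$ is Gibbs' inequality. For the converse, mix the conditional law of $\xi$ given $Y$ with a small multiple of the uniform law, and approximate the result in $L^1$ by continuous functions.
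\end{proof}

In particular, a fixed predictor still gives almost the same upper bound when $Y$ is known only up to a small error.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Notation and preliminaries}

We use the upper half-space, with hyperbolic distance $\mathsf d$ and base point $o=(0,1)$. Let $K$ be the stabilizer of $o$ in the M\"obius group. Every M\"obius map is uniquely of the form $f\circ s$, where $f(x)=rx+y$ with $r>0$, and $s\in K$. It sends $o$ to $(y,r)$.

Fix an ordered finite symmetric generating set of $\Gamma$, to be used as an alphabet. Represent each element by its shortlex-least word. Subwords of such words are again shortlex-least. Let $\Sigma$ be the space of one-sided sequences all of whose subwords are of this kind, with shift $\sigma$. For a word $w$ let $\gamma_w$ be the product of its letters, and let $\ell(w)=\mathsf d(o,\gamma_wo)$. By convex cocompactness, the paths $n\mapsto\gamma_{\om|n}o$ are uniform quasi-geodesics. Their endpoints define a continuous surjection $\pi:\Sigma\to\Lambda$.

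For $(s,\om)\in K\times\Sigma$ define $s_n\in K$, $\ell_n$, $y_n$ and $x_n$ by
\[
s\gamma_{\om|n}=f_n\circ s_n,\qquad f_n(x)=e^{-\ell_n}x+y_n,\qquad x_n=s_n\pi(\sigma^n\om).
\]
Thus $x_0=f_n(x_n)$. Let $T(s,\om)=(s_1,\sigma\om)$, and let $\X$ be the closure of $\bigcup_{j\ge0}T^j(\{\mathrm{id}\}\times\Sigma)$. A word is \emph{admissible from $s$} if it is a prefix of some $\om$ with $(s,\om)\in\X$. The following properties hold.

\begin{enumerate}
\item[(a)] $x_0$ is bounded on $\X$.
\item[(b)] On $\X$ we have $\ell_n=\ell(\om|n)+O(1)$ and $C^{-1}n-C\le\ell_n\le Cn$.
\item[(c)] There is a continuous $c:\Sigma\to\R$ such that, for each fixed $C>0$ and uniformly in $\om$,
\[
\log\mu\big(B(\pi\om,Ce^{-\ell(\om|n)})\big)=-\sum_{j<n}c(\sigma^j\om)+o(n).
\]
\item[(d)] Given $s$, $x\in\R^d$ and $C$, at most $O_C(n)$ words of length $n$ admissible from $s$ satisfy $|x-y_n|\le Ce^{-\ell_n}$.
\end{enumerate}

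Indeed, the orbit $\Gamma o$ is bounded in the Euclidean metric. So $\gamma_wo$ has height comparable to $e^{-\ell(w)}$. By the Morse lemma it lies within Euclidean distance $O(e^{-\ell(w)})$ of $\pi\om$ whenever $w$ is a prefix of $\om$, and $\ell$ is additive along $\om$ up to $O(1)$. This gives (a) and (b).

For (c), take $c(\om)=-\log J_{\om_0}(\pi\sigma\om)$. The preimage of the ball under $\gamma_{\om|n}$ contains a ball of fixed radius centred on $\Lambda$. Its measure is therefore comparable to $1$, as $\mu$ has full support. The preimage under $\gamma_{\om|j}$ lies within spherical distance $O(e^{\ell_j-\ell_n})$ of $\pi\sigma^j\om$. Now use the chain rule and uniform continuity. For (d), the points $s\gamma_wo$ in question lie in a bounded neighbourhood of a vertical segment of length $O(n)$, and $\Gamma$ is discrete.

Until Section \ref{sec:concl} we use only (a)--(d). Note that they imply that $y_n$ is bounded on $\X$.

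\begin{lemma}\label{lem:stable}
Let $(s,\om)\in\X$, and let $\tilde s\in K$ be within a sufficiently small distance $\eta$ of $s$. Then the quantities $\tilde s_n,\tilde\ell_n,\tilde x_n$ defined by $(\tilde s,\om)$ are within $O(\eta)$ of $s_n,\ell_n,x_n$, uniformly in $n$.
\end{lemma}

\begin{proof}
Let $g=\tilde ss^{-1}$ and $\tilde f(x)=e^{-\ell_n}x+g(y_n)$. The M\"obius map
\[
\tilde f^{-1}gf_n(x)=e^{\ell_n}\big(g(y_n+e^{-\ell_n}x)-g(y_n)\big)
\]
is $O(\eta)$-close to the identity on the unit ball, hence in the group. Since $\tilde s\gamma_{\om|n}=\tilde f\circ(\tilde f^{-1}gf_n)\circ s_n$, the claim follows.
\end{proof}

A \emph{process} is an ergodic $T$-invariant measure on $\X$, extended to a two-sided stationary sequence $(s_j,\om_j)_{j\in\mathbb Z}$. Let $\F_j$ be generated by $s_j$ and the letters $\om_i$, $i<j$. Since $s_j$ can be recovered from $s_{j+1}$ and $\om_j$, we have $\F_{j+1}=\F_j\vee\sigma(\om_j)$. For a linear subspace $U\subset\R^d$, with orthogonal projection $P_U$, put
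\begin{gather*}
\chi=\E\ell_1>0,\qquad\bar c=\E c,\qquad h=H(\om_0\mid\F_0),\\
h_U=H(\om_0\mid\F_0,P_Ux_0),\qquad\alpha_U=\frac{h-h_U}{\chi}.
\end{gather*}
Let $\mu_j$ be the conditional law of $x_j$ given $\F_j$.

Let $j(t)$ be the first $j\ge0$ with $\ell_j\ge t$. Then $\ell_{j(t)}=t+O(1)$, and each $j$ equals $j(t)$ for $O(1)$ integers $t$. Hence, by the ergodic theorem, a stationary event of probability $\eps$ occurs at the times $j(t)$ with upper frequency $O(\eps)$. The same is true, almost surely, of the conditional expectation of the frequency given $\F_0$.

\subsection{A variational principle}

\begin{proposition}\label{prop:var}
Let $F_N$, $N\ge1$, belong to a $C^1$-compact family of submersions to $\R^k$ on a neighbourhood of $Z$. Suppose that
\[
\tau=\liminf_{N\to\infty}-\frac1N\log\sum_{Q\in\D_N}F_N\mu(Q)^q
\]
is finite. Then there are a process and a $k$-dimensional subspace $U$ with
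\begin{equation}\label{eq:var}
\tau\chi\ge q\bar c-h-(q-1)h_U.
\end{equation}
\end{proposition}

\begin{proof}
Work along a subsequence that realizes the lower limit. For each $\om\in\pi^{-1}Z$ take the shortest prefix $w$ with $\ell(w)\ge N$. For each word $w$ so obtained, choose one such sequence $\om^w$. Put
\[
c_w=\sum_{j<|w|}c(\sigma^j\om^w),\qquad Q_w=[F_N(\pi\om^w)]_N .
\]
The balls $B(\pi\om^w,Ce^{-N})$ cover $Z$. By (c), the moment sum is at most
\[
e^{o(N)}\sum_Q\Big(\sum_{w:\,Q_w=Q}e^{-c_w}\Big)^q .
\]
Classify the words by $|w|$ and $\lfloor c_w\rfloor$, and then by the dyadic size of their fibre under $w\mapsto Q_w$ within the class. There are $O(N^3)$ classes. If $w$ is uniformly distributed on a suitable class, whose words have length $n$, we obtain
\begin{equation}\label{eq:finite}
-\tau N\le H(w)+(q-1)H(w\mid Q_w)-q\,\E c_w+o(N).
\end{equation}

Let $L_w=DF_N(\pi\om^w)$. Consider the law of $(T^j(\mathrm{id},\om^w),L_w)$, with $j$ uniform in $\{0,\dots,n-1\}$. Pass to a weak limit. It is invariant under $T\times\mathrm{id}$, its last coordinate $L$ has rank $k$, and $N/n\to\chi$ and $\E c_w/n\to\bar c$.

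Given $\eps>0$, there is $j_0$ such that the following holds for $j_0\le j\le n-j_0$. The prefix $w|j$ determines $s_j$ exactly, and $L_w$ within $\eps$. Together with $Q_w$ it determines $L_wx_j$ within $\eps$, because
\[
L_wx_j=e^{\ell_j}\big(F_N(\pi\om^w)-F_N(y_j)\big)+o(1)\qquad(j\to\infty).
\]
The chain rule and Lemma \ref{lem:pred} therefore give
\begin{align*}
\limsup H(w)/n&\le H(\om_0\mid\F_0,L),\\
\limsup H(w\mid Q_w)/n&\le H(\om_0\mid\F_0,L,Lx_0).
\end{align*}
So \eqref{eq:finite} yields \eqref{eq:var} for the limit measure, with these conditional entropies.

Ergodic averages can be computed backwards in time. Hence the invariant $\sigma$-algebra is contained in $\F_0\vee\sigma(L)$ modulo null sets, and every term is an average over the ergodic components. Choose a component that satisfies the inequality. On it $L$ is constant, and we take $U=(\ker L)^\perp$.
\end{proof}

\begin{lemma}\label{lem:compare}
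For every process, $\tau(\mu,q)\chi\le q\bar c-h$. If $S$ is an $\F_0$-measurable random sphere that contains $\pi\om$ almost surely, then $\beta(S)\chi\le\bar c-h$ almost surely. In particular $\bar c\ge h$.
\end{lemma}

\begin{proof}
Condition on a typical value of $\F_0$. By the ergodic theorem,
\[
-\frac1n\log\PP(\om|n\mid\F_0)\to h,\qquad\frac{\ell(\om|n)}n\to\chi,\qquad\frac1n\sum_{j<n}c(\sigma^j\om)\to\bar c.
\]
So for large $n$ there are at least $e^{(h-\eps)n}$ words $w$ with an extension $\om^w$ for which $B(\pi\om^w,e^{-\ell(w)})$ is centred on $S$, has radius at most $e^{-(\chi-\eps)n}$, and has mass at least $e^{-(\bar c+\eps)n}$. By (d), no point lies in more than $O(n)$ of these balls. Both inequalities follow.
\end{proof}

\subsection{The conditional measures}

Fix a process.

\begin{lemma}\label{lem:dim}
For every $U$, we have $t^{-1}H(P_U\mu_0,t)\to\alpha_U$ in $L^1$. The function $U\mapsto\alpha_U$ is lower semicontinuous on each Grassmannian.
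\end{lemma}

\begin{proof}
Let $X=P_Ux_0$, $w=\om|n$ and $Q=[X]_{\chi n}$. Write $I(\cdot\mid\cdot)$ for conditional information. Given $\F_j$, the vectors $X$ and $P_Ux_j$ determine each other. Hence $I(w\mid\F_0)$ and $I(w\mid\F_0,X)$ are ergodic sums, equal to $hn+o(n)$ and $h_Un+o(n)$ in $L^1$.

For $j\le(1-\eps)n$, the data $(\F_j,Q)$ determine $P_Ux_j$ within $O(e^{\ell_j-\chi n})$. This error tends to zero in probability, uniformly in $j$. By Lemma \ref{lem:pred}, $H(w\mid\F_0,Q)\le h_Un+o(n)$. On the other hand,
\[
\E\exp\big(I(w\mid\F_0,X)-I(w\mid\F_0,Q)\big)\le1 .
\]
Together these show that $I(w\mid\F_0,Q)=h_Un+o(n)$ in $L^1$. Also $H(Q\mid\F_0,w)=o(n)$, since $|x_0-y_n|\lesssim e^{-\ell_n}$. Therefore
\[
I(Q\mid\F_0)=I(w\mid\F_0)-I(w\mid\F_0,Q)+I(Q\mid\F_0,w)=(h-h_U)n+o(n)
\]
in $L^1$. Take conditional expectations given $\F_0$. Finally, Lemma \ref{lem:pred} expresses $h_U$ as an infimum of continuous functions of $U$.
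\end{proof}

In particular, $\alpha_U\le\alpha_{U'}+\dim U-\dim U'$ whenever $U'\subset U$. We call $U\ne\{0\}$ \emph{unsaturated} if $\alpha_U<\alpha_{U'}+1$ for every hyperplane $U'$ of $U$.

Let $E_j$ be the affine hull of $\supp\mu_j$.

\begin{lemma}\label{lem:flat}
Almost surely $E_0=f_n(E_n)$, and the $E_j$ are parallel to a fixed linear subspace $E$. Every polynomial of degree at most $3$ that vanishes on $\supp\mu_0$ vanishes on $E_0$. If $E=\{0\}$, then $h=0$.
\end{lemma}

\begin{proof}
We have $f_1(\supp\mu_1)\subset\supp\mu_0$, so $f_1(E_1)\subset E_0$. By stationarity the dimensions agree, so equality holds. As $f_1$ is a homothety, ergodicity gives the fixed subspace $E$.

Let $\mathcal Z_j$ be the space of polynomials of degree at most $3$ that vanish on $\supp\mu_j$. In the same way, $\mathcal Z_j=\mathcal Z_0\circ f_j$. The spaces
\[
\mathcal Z_j^*=\{P(x_j+\cdot):P\in\mathcal Z_j\}
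\]
form a stationary sequence, and $\mathcal Z_j^*$ is obtained from $\mathcal Z_0^*$ by the substitution $x\mapsto e^{-\ell_j}x$. So the sequence converges in the Grassmannian to a dilation-invariant space. A convergent stationary sequence is constant.

Hence $\mathcal Z_0$ is invariant under the vector field $(y-x)\cdot\nabla_y$ for $\mu_0$-almost every $x$. Subtracting these fields, we see that $\mathcal Z_0$ is invariant under derivatives along $E$, and so under translations by $E$. Thus its elements vanish on $E_0$.

If $E=\{0\}$, then $x_0$ is $\F_0$-measurable, and (d) gives $H(\om|n\mid\F_0)=O(\log n)$.
\end{proof}

\subsection{Growth of entropy}

In this subsection $U$ is unsaturated, $\alpha=\alpha_U$ and $X=P_Ux_0$. The next lemma is a version of Hochman's entropy growth phenomenon \cite{Ho1,Ho2}. We give a direct proof.

\begin{lemma}\label{lem:growth}
For all $\lambda,C_0>0$ there is $\vartheta>0$ such that the following holds with probability tending to $1$ as $m\to\infty$. Every probability measure $\theta$ on $U$, with support of diameter at most $C_0$ and with $H(\theta,m)\ge\lambda m$, satisfies
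\[
H(\theta*P_U\mu_0,m)\ge(\alpha+\vartheta)m .
\]
\end{lemma}

\begin{proof}
Let $\alpha_*$ be the minimum of $\alpha_{U'}$ over the hyperplanes $U'$ of $U$. It is attained by lower semicontinuity, so $\Delta=\alpha_*+1-\alpha>0$. We first claim that for each $\eps>0$, with probability tending to $1$ as $b\to\infty$,
\begin{equation}\label{eq:uniform}
H(P_U\mu_0,b)\ge(\alpha-\eps)b,\qquad H(P_{U'}\mu_0,b)\ge(\alpha_*-\eps)b\quad\text{for all }U'.
\end{equation}
The first bound is Lemma \ref{lem:dim}. For the second, fix $U'$ and $\eps'>0$, and take $b_0$ large. With probability at least $1-\eps'$, we have $H(P_{U''}\mu_0,b_0)\ge(\alpha_*-\eps')b_0$ for all $U''$ within $e^{-b_0}$ of $U'$. Apply (E2) with windows of length $b_0$, and condition the window at $t$ on $\F_{j(t)}$. This gives, almost surely,
\[
\liminf_{b\to\infty}\ \inf_{U''}b^{-1}H(P_{U''}\mu_0,b)\ge\alpha_*-O(\eps').
\]
Finitely many such neighbourhoods cover all the hyperplanes, and the claim follows.

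Now let $\theta$ be as in the statement. For each $t$, let $a,a'$ have law $\theta$, lie in the same cube of $\D_t$, and be conditionally independent given this cube. If $\PP(|a-a'|\ge e^{-t-m_0})<\lambda_1$, then $H([a]_{t+m_0}\mid[a]_t)=O(1+\lambda_1m_0)$. So by (E2) there are $m_0,\lambda_1>0$, depending only on $\lambda$, such that
\[
\PP(|a-a'|\ge e^{-t-m_0})\ge\lambda_1
\]
for at least $\lambda_1m$ values of $t<m$. Call these values \emph{active}.

Fix $\eps$ much smaller than $\lambda_1\Delta$, then $b$ large, and put $J'=\lceil e^{2b}\rceil$. Let $J$ be large in terms of $J'$, $m_0$ and $\lambda_1$. Let $Y$ be the sum of $X$ and $J$ samples of $\theta$, independent of each other and of the process.

For a given $t\ge b$, generate each sample by drawing a pair $(a,a')$ and choosing one of its members with a fair coin. If $t$ is active, then by pigeonholing, with probability at least $1/2$ there are $J'$ pairs whose differences lie within $e^{-t}/J'$ of a single vector $v$, where $e^{-t-m_0}\le|v|\lesssim e^{-t}$. Select $J'$ such pairs if they exist. Let $\G$ be generated by $\F_{j(t-b)}$, all the pairs, and the coins of the unselected pairs.

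When the selection succeeds,
\[
Y=X+Bv+(\text{a $\G$-measurable vector})+O(e^{-t}),
\]
where $B$ is binomial with $J'$ trials and is independent of $X$ given $\G$. Note that $H(B)\ge b-O(1)$ and that $B$ has standard deviation $O(e^b)$. Whether or not the selection succeeds, (E1) gives $H([Y]_{t-b}\mid\G)=O(1)$.

Suppose that $\mu_{j(t-b)}$ satisfies \eqref{eq:uniform}. Then the conditional entropy of $[Y]_t$ given $\G$ is at least $(\alpha-\eps)b-O(1)$. If the selection succeeds, it is at least
\[
(\alpha_*-\eps)b+H(B)-O(m_0)\ge(\alpha+\Delta-\eps)b-O(m_0).
\]
Indeed, the component of $Y$ orthogonal to $v$ supplies the first term. This component is determined by $X$ up to $O(e^{-t})$, while given $X$ the cube $[Y]_t$ determines $B$ up to $O(e^{m_0})$ choices.

The times at which \eqref{eq:uniform} fails have small frequency. Summing with (E2), we obtain
\[
H(\theta^{*J}*P_U\mu_0,m)\ge(\alpha+\lambda_1\Delta/4)m
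\]
for all $\theta$, with probability tending to $1$. By (E3) and Lemma \ref{lem:dim}, we may take $\vartheta=\lambda_1\Delta/(8J)$.
\end{proof}

We deduce that the first $n$ letters contribute almost no entropy at scales beyond $e^{-\chi n}$.

\begin{proposition}\label{prop:hidden}
Let $R>2\chi$, let $R'$ be an integer that is large in terms of $R$, and let $D=(\om_n,\dots,\om_{R'n-1})$. Then
\[
H([X]_{Rn}\mid[X]_{\chi n},\F_0,D)=o(n).
\]
\end{proposition}

\begin{proof}
Otherwise there are $\lambda',\eps>0$ such that, for infinitely many $n$,
\begin{equation}\label{eq:contra}
H([X]_{t_1}\mid[X]_{t_0},\F_0,D)\ge\lambda'n,\qquad t_0=\lceil(\chi+\eps)n\rceil,\quad t_1=\lfloor Rn\rfloor .
\end{equation}
We will take $m$ large, then $\eta$ small, then $n$ large. The $O(1)$ terms below do not depend on these choices.

Let $z=(\tilde s_n,\tilde\ell_n)$ approximate $(s_n,\ell_n)$ in a fixed $\eta$-net, so that $H(z)=O(\log n)$. Starting from $z$ and using the letters $\om_n,\om_{n+1},\dots$, define $\tilde s_j,\tilde\ell_j$ for $j\ge n$. By Lemma \ref{lem:stable} they stay within $O(\eta)$ of $s_j,\ell_j$. The event $\tilde\ell_n\le t_0-\eps n/2$ is determined by $z$ and has probability tending to $1$. Its complement contributes $o(n)$ to the sums below, so we disregard it.

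For $t_0\le t<t_1$, let $i(t)$ be the first $j\ge n$ with $\tilde\ell_j\ge t$. This is a stopping time, $\ell_{i(t)}=t+O(1)$, and each $j$ equals $i(t)$ for $O(1)$ values of $t$. Write
\[
e^tX=A_t+B_t,\qquad A_t=e^tP_Uy_{i(t)},\qquad B_t=e^{t-\ell_{i(t)}}P_Ux_{i(t)}.
\]
Let $\G_t$ be generated by $\F_0$, $z$, the letters $\om_n,\dots,\om_{i(t)-1}$ and the cube $[A_t]_0$. Then $\G_t\subset\F_{i(t)}$, and $A_t$ is $\F_{i(t)}$-measurable. Let $\theta_t$ be the law of $A_t$ given $\G_t$, and let $\nu_t$ be the law of $B_t$ given $\F_{i(t)}$. The measure $\nu_t$ is a copy of $P_U\mu_{i(t)}$, scaled by a factor comparable to $1$.

If $\eta$ is small, then $z$ and $D$ determine $B_t$ within $e^{-m}$. Hence
\[
H([X]_{t+m}\mid[X]_t,\F_0,z,D)\le\E H(\theta_t,m)+O(1).
\]
By \eqref{eq:contra} and (E2), there is $\lambda>0$, depending only on $\lambda'$ and $R$, with the following property. If $t$ is uniform in $[t_0,t_1)$, then $H(\theta_t,m)\ge\lambda m$ with probability at least $\lambda$.

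Next, $\mu_j$ is $\F_j$-measurable. So it can be approximated arbitrarily well, in expected Kantorovich distance, by a continuous function of $s_j$ and of finitely many letters preceding $\om_j$. Evaluate this function at $\tilde s_{i(t)}$, and use $\tilde\ell_{i(t)}$ for the scaling. Since $i(t)-n\to\infty$, this yields $\G_t$-measurable measures $\tilde\nu_t$ whose expected distance to $\nu_t$, averaged over $t$, is at most $e^{-m}$.

The law of $A_t+B_t$ given $\G_t$ is $\E[\delta_{A_t}*\nu_t\mid\G_t]$. On average it is within $e^{-m}$ of $\theta_t*\tilde\nu_t$, and hence within $2e^{-m}$ of $\theta_t*\nu_t$. Also $H([X]_t\mid\G_t)=O(1)$. By (E1), on average over $t$,
\[
H([X]_{t+m}\mid[X]_t,\F_0)\ge\E H(\theta_t*\nu_t,m)-O(1).
\]
Outside an event whose averaged probability tends to zero as $m\to\infty$, Lemma \ref{lem:dim} gives $H(\theta_t*\nu_t,m)\ge(\alpha-o(1))m$. Outside such an event, Lemma \ref{lem:growth} improves this to $(\alpha+\vartheta)m$ whenever $H(\theta_t,m)\ge\lambda m$. Here $\vartheta>0$ does not depend on $m$. So for large $m$, (E2) gives
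\[
H([X]_{t_1}\mid[X]_{t_0},\F_0)\ge(\alpha+\lambda\vartheta/2)(t_1-t_0).
\]
This contradicts Lemma \ref{lem:dim}.
\end{proof}

\subsection{Near coincidences}

Fix a ball $B_0$ that contains the unit neighbourhood of all values of $x_0$. We say that $x^1,\dots,x^p\in E_n\cap B_0$ are \emph{$\kappa$-norming} if
\[
\max_i|P(x^i)|\ge\kappa\sup_{E_n\cap B_0}|P|
\]
for every polynomial $P$ of degree at most $3$.

\begin{proposition}\label{prop:partners}
Let $U$ be unsaturated and $0<\eps<h_U$. There are $p$ and $\kappa>0$ with the following property. For every $R$ and all large $n$, there are a realization of the process, $\kappa$-norming points $x^1,\dots,x^p$, and a set $\V$ of at least $e^{(h_U-\eps)n}$ words of length $n$, such that each $v\in\V$ is admissible from $s_0$, has $\ell(v)\le(\chi+\eps)n$, and satisfies
\begin{equation}\label{eq:partner}
|P_U(g_vx^i-x^i)|\le e^{-Rn},\qquad\dist(g_vx^i,E_n)\le e^{-Rn}\qquad(1\le i\le p).
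\end{equation}
Here $g_v=s_n\gamma_w^{-1}\gamma_vs_n^{-1}$ and $w=\om|n$.
\end{proposition}

\begin{proof}
Given $\F_n$, draw $p$ independent continuations of the process. Let $x^i$, $X^i$ and $D^i$ be the corresponding values of $x_n$, $P_Ux_0$ and $D$. We use Proposition \ref{prop:hidden} with $R_1=R+C$ in place of $R$, where $C$ is a large constant, and with $R'$ large.

By conditional independence,
\[
H(w,D^1,\dots,D^p\mid\F_0)=hn+ph(R'-1)n .
\]
An $\eta$-approximation of $s_n$ has bounded entropy. Together with the subsequent letters, it determines all later $s_j$ within $O(\eta)$. So Lemma \ref{lem:pred} gives $H(D^i\mid\F_0)\le h(R'-1)n+o(n)$. It follows that
\[
H(w\mid\F_0,D^1,\dots,D^p)\ge hn-o(n).
\]
The $X^i$ are within $O(e^{-\ell_n})$ of each other. By Lemma \ref{lem:dim}, the cubes $[X^i]_{\chi n}$ therefore have joint entropy $(h-h_U)n+o(n)$ given $\F_0$. By Proposition \ref{prop:hidden}, refining them to $[X^i]_{R_1n}$ adds only $o(n)$ once the $D^i$ are known. Thus, if $\G$ is generated by $\F_0$, the $D^i$ and the cubes $[X^i]_{R_1n}$,
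\[
H(w\mid\G)\ge h_Un-o(n).
\]

Let $\V$ be the set of words $v$ with $\PP(w=v\mid\G)>0$ and $\ell(v)\le(\chi+\eps)n$. Since $\PP(w\in\V)\to1$, we get $\E\log(1+|\V|)\ge h_Un-o(n)$. As $\log(1+|\V|)=O(n)$, we have $|\V|\ge e^{(h_U-\eps)n}$ with probability at least some $c(\eps)>0$, for all large $n$. By Lemma \ref{lem:flat}, we can choose $p$ and $\kappa$, depending only on $\eps$, so that the $x^i$ are $\kappa$-norming with probability greater than $1-c(\eps)/2$. Take a typical realization with both properties.

Let $v\in\V$. For each $i$ there is a sequence beginning with $vD^i$ that codes, in the chart $s_0$, a point of $E_0$ whose projection lies in $[X^i]_{R_1n}$. If $R'$ is large, this point is within $e^{-R_1n}$ of
\[
s_0\gamma_vs_n^{-1}x^i=f_n(g_vx^i).
\]
Now $X^i=P_Uf_n(x^i)$ and $E_0=f_n(E_n)$. Applying $f_n^{-1}$, which expands by at most $e^{O(n)}$, gives \eqref{eq:partner}.
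\end{proof}

\subsection{Conclusion of the proof}\label{sec:concl}

We now use the non-linearity of the action of $\Gamma$.

\begin{proposition}\label{prop:rigid}
If $U$ is unsaturated, then $h_U=0$ or $E\perp U$.
\end{proposition}

\begin{proof}
Suppose that $h_U>0$, and that some unit vector $e\in U$ is not orthogonal to $E$. Apply Proposition \ref{prop:partners} with $\eps=h_U/2$, and let $\xi=s_0^{-1}\infty$.

If $v$ is admissible from $s_0$, the vertical ray above $s_0\gamma_vo$ passes within bounded distance of $o$. Equivalently, $\gamma_v^{-1}o$ lies within bounded distance of the ray from $o$ to $\gamma_v^{-1}\xi$. Also $\mathsf d(o,\gamma_v^{-1}o)\le C_1n$. Two rays from $o$ whose endpoints are within spherical distance $e^{-C_1n}$ stay boundedly close for time $C_1n$. So if $\gamma_v^{-1}\xi$ is within $e^{-C_1n}$ of $\gamma_w^{-1}\xi$, then $\gamma_v^{-1}o$ lies in a bounded neighbourhood of one fixed segment of length $O(n)$. This happens for only $O(n)$ words $v$.

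Choose $v\in\V$ for which it does not happen. We have $s_n\gamma_w^{-1}\xi=\infty$, and $s_n$ is a spherical isometry. Hence the pole
\[
a=g_v^{-1}\infty=s_n\gamma_v^{-1}\xi
\]
is finite, and $|a|\lesssim e^{C_1n}$. A M\"obius map with pole $a$ has the form $b+rO(x-a)/|x-a|^2$, with $O$ orthogonal. Therefore
\[
P(x)=|x-a|^2\,\langle e,x-g_vx\rangle
\]
is a polynomial of degree $3$, and its cubic part is $|x|^2\langle e,x\rangle$. This cubic form is fixed and does not vanish identically on $E$. So the supremum of $|P|$ on $E_n\cap B_0$ is bounded below by a positive constant independent of $n$. But \eqref{eq:partner} gives $|P(x^i)|\lesssim e^{(2C_1-R)n}$. For $R>2C_1$ and large $n$, this contradicts the norming property.
\end{proof}

\begin{corollary}\label{cor:alt}
For every process and every $k$-dimensional subspace $U$, either $h_U=0$, or
\[
h_U=h-(k-j)\chi\qquad\text{for some integer }0\le j\le\min(k,\codim E).
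\]
\end{corollary}

\begin{proof}
Choose $W\subset U$ of least dimension $j$ such that $\alpha_U=k-j+\alpha_W$. If $j=0$, the second alternative holds. Otherwise $W$ is unsaturated. If $h_W=0$, then $h_U\le h_W=0$. If not, $E\perp W$ by Proposition \ref{prop:rigid}. Then $P_Wx_0$ is $\F_0$-measurable, so $\alpha_W=0$, and $j\le\codim E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\tau$, the process and $U$ from Proposition \ref{prop:var}. If $h_U=0$, then \eqref{eq:var} and Lemma \ref{lem:compare} give $\tau\ge\tau(\mu,q)$. Otherwise Corollary \ref{cor:alt} gives
\begin{equation}\label{eq:flatcase}
\tau\ge q\,\frac{\bar c-h}{\chi}+(q-1)(k-j).
\end{equation}
If $E=\{0\}$ then $h=0$ and we are in the first case. So $S=s_0^{-1}(E_0\cup\{\infty\})$ is a sphere of positive dimension. It is $\F_0$-measurable, contains $\pi\om$, and has codimension at least $j$. By Lemma \ref{lem:compare},
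\[
\tau\ge q\,\beta(S)+(q-1)(k-\codim S)_+ .
\]
Thus $\tau\ge\tau_k(q)$. Since the sequence $F_N$ was arbitrary, the bound is uniform.

Conversely, $\tau(F\mu,q)\le\tau(\mu,q)$ when $F$ is linear and $Z=\Lambda$. Let $S$ be a sphere that meets $\Lambda$. Cover a neighbourhood of $S\cap\Lambda$ in $\Lambda$ by finitely many compact sets $Z_i$, each with a submersion $F_i$ whose first $\min(k,\codim S)$ components vanish on $S$. Then $F_i$ maps $Z_i\cap S^{(r)}$ into $O(r^{-(k-\codim S)_+})$ cubes of side comparable to $r$. By H\"older's inequality, some $i$ satisfies
\[
\tau(F_i\mu,q)\le q\,\beta(S)+(q-1)(k-\codim S)_+ .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Under the hypothesis, $\mu$ is absolutely decaying \cite{StU}. That is, there are $C,a>0$ such that the $\eps\rho$-neighbourhood of any hyperplane has relative measure at most $C\eps^a$ in any ball of radius $\rho\le1$ centred on $\Lambda$. In a ball of radius $\sqrt r$, a proper sphere $S$ lies within $O_S(r)$ of a hyperplane. So $\beta(S)\ge a/2$. Theorem \ref{thm:main} now gives $D_q(F\mu)\ge\min(\delta,k)$ for $q\le1+a/(2\delta)$. The opposite inequality is trivial.
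\end{proof}

\section{Proofs of Theorems \ref{thm:alg} and \ref{thm:ss}}

\subsection{Counting in cosets}

The constant in the next lemma must be uniform over subgroups. We write $(y|z)_x$ for the Gromov product.

\begin{lemma}\label{lem:coset}
For each $\eps>0$ there is $C_\eps$ with the following property. Let $\Gamma'$ be any subgroup of $\Gamma$, and let $\gamma\in\Gamma$. Let $\V$ be a set of shortlex words of length $n$ with $\gamma_v\in\Gamma'\gamma$ and $\ell(v)\le L$ for all $v\in\V$. Then
\[
|\V|\le C_\eps(1+L)\,e^{\delta(\Gamma')L+\eps n}.
\]
\end{lemma}

\begin{proof}
Choose words $u,u'$ that maximize $e^{\eps(|u|+|u'|)}\#\{v':uv'u'\in\V\}$, and replace $\V$ by the set of middle words $v'$. This loses at most a factor $e^{\eps n}$, conjugates $\Gamma'$, and increases $L$ by $O(1)$. Now each prefix or suffix of length $b$ is shared by at most $e^{-\eps b}|\V|$ words. Fix $b$ large in terms of $\eps$. We may assume that the words have length at least $b$, since otherwise $|\V|$ is bounded.

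Let $C$ be a large constant depending on $\Gamma$. Consider a family of words for which $(\gamma_v^{-1}o|\gamma_{v'}^{-1}o)_o\ge Cb$ for all pairs $v\neq v'$. The corresponding geodesics fellow travel for time $Cb$, so the words have only $O(b)$ different suffixes of length $b$. Such a family therefore contains less than half of $\V$. The same holds with $\gamma_v$ in place of $\gamma_v^{-1}$, using prefixes.

For $\delta(\Gamma')<s<d+1$ put $\Phi(z)=\sum_{y\in\Gamma'o}e^{-s\,\mathsf d(z,y)}$. This function is finite and $\Gamma'$-invariant. Call $v$ \emph{bad} if the points $y$ with $(y|o)_{\gamma_vo}\ge2Cb$ carry more than half of the sum $\Phi(\gamma_vo)=\Phi(\gamma o)$. Move $\gamma_vo$ to $\gamma o$ by the element $\gamma\gamma_v^{-1}\in\Gamma'$. After this move, any two bad words $v,v'$ have such a point $y$ in common. By hyperbolicity, $(\gamma_v^{-1}o|\gamma_{v'}^{-1}o)_o\ge Cb$. So at least half of the words are not bad.

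If $(y|o)_{\gamma_vo}<2Cb$, then $\gamma_vo$ lies within $O(b)$ of the segment $[o,y]$. For a given $y$ this happens for $O_b(1+L)$ words. Since $\mathsf d(o,y)\le L+\mathsf d(\gamma_vo,y)$, summing over the words that are not bad gives
\[
|\V|\,e^{-sL}\,\Phi(\gamma o)\lesssim_b(1+L)\,\Phi(o).
\]
Now exchange the roles of $o$ and $\gamma o$, using the points $\gamma\gamma_v^{-1}o\in\Gamma'o$ and prefixes. This gives the same inequality with $\Phi(o)$ and $\Phi(\gamma o)$ interchanged. Multiply the two inequalities and let $s\downarrow\delta(\Gamma')$.
\end{proof}

\subsection{Closing up spheres}

\begin{proposition}\label{prop:closing}
If $\Gamma$ is algebraic, then every process satisfies
\[
h/\chi\le\sup\{\delta(\Gamma_S):\dim S=\dim E\}.
\]
\end{proposition}

\begin{proof}
We may assume that $h>0$, so that $\dim E\ge1$. For the Patterson--Sullivan measure, (c) gives $\bar c=\delta\chi$. So $h\le\delta\chi$ by Lemma \ref{lem:compare}, which settles the case $E=\R^d$.

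Otherwise let $U=E^\perp$. Then $\alpha_U=0$, so $U$ is unsaturated and $h_U=h$. Apply Proposition \ref{prop:partners} with a small $\eps$. Below, $C$ denotes constants that do not depend on $R$ or $n$.

In the Lorentz model, a point $x\in\R^d$ corresponds to the light vector $(1,x,|x|^2)$. A sphere corresponds to the Lorentzian subspace spanned by its light vectors. Let $V_0$ be the subspace of the sphere $E_n\cup\{\infty\}$. It ranges over a compact family of Lorentzian subspaces. By the norming property, every unit vector of $V_0$ is a combination of the light vectors of the $x^i$ with bounded coefficients.

The matrices $g_v^{\pm1}$ have norm at most $e^{Cn}$, and $|g_vx^i|\le e^{Cn}$. So \eqref{eq:partner} shows that $g_vV_0$ is within $e^{(C-R)n}$ of $V_0$. Let $\Pi$ be the Lorentz-orthogonal projector onto $s_n^{-1}V_0$. It has bounded norm, and the elements $\gamma=\gamma_w^{-1}\gamma_v$, $v\in\V$, satisfy
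\[
\|\gamma\Pi-\Pi\gamma\|\le e^{(C-R)n}.
\]

Consider the linear system $\gamma\Pi'=\Pi'\gamma$, with $\gamma$ ranging over these elements. The number of unknowns is fixed. In a suitable fixed basis, the coefficients lie in a fixed real number field and have logarithmic height $O(n)$. By Liouville's inequality, every non-zero minor is at least $e^{-Cn}$ in absolute value. By Cramer's rule, there is a real solution $\Pi'$ within $e^{(C-R)n}$ of $\Pi$.

Take $R$ large. The spectral projector of $\Pi'$ for its eigenvalues near $1$ is real, is close to $\Pi$, and commutes with all the $\gamma$. Its range is therefore an invariant Lorentzian subspace of the same dimension as $V_0$. Let $S$ be the corresponding sphere. All the $\gamma_v$, $v\in\V$, lie in the coset $\gamma_w\Gamma_S=\Gamma_{\gamma_wS}\,\gamma_w$. By Lemma \ref{lem:coset},
\[
(h-\eps)n\le\delta(\Gamma_S)(\chi+\eps)n+\eps n+O_\eps(\log n).
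\]
Let $n\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
For (ii), insert $\bar c=\delta\chi$ and Proposition \ref{prop:closing} in \eqref{eq:flatcase}. This gives the lower bound for $\tau_k(q)$. If $\Gamma_S$ is non-elementary, its limit set lies in $S\cap\Lambda$ and has Hausdorff dimension at least $\delta(\Gamma_S)$ \cite{BJ}. Hence $\beta(S)\le\delta-\delta(\Gamma_S)$. If $\Gamma_S$ is elementary, then $\delta(\Gamma_S)=0$, and the corresponding term exceeds $\delta(q-1)$. Theorem \ref{thm:main} now gives equality.

For (i), write $M$ locally as a level set of a submersion $F$, and let $\mu$ be the Patterson--Sullivan measure. Suppose that a compact piece of $\Lambda\cap M$ contains $N$ points that are $r$-separated. Then $F\mu$ gives mass at least a constant times $Nr^\delta$ to a ball of radius $O(r)$. So the upper box dimension of the piece is at most $\delta-\tau_k(q)/q$. Letting $q\to\infty$ in (ii) gives the upper bound. The right side of (i) is non-negative, because of the spheres of dimension zero.

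For the lower bound, we may consider only non-elementary $\Gamma_S$. If $\codim S\ge k$, take a sphere $M\supset S$ of codimension $k$. Otherwise, conjugate $S$ to an affine subspace and apply the Marstrand--Mattila slicing theorem \cite[Chapter 10]{Ma} to the limit set of $\Gamma_S$ inside $S$.

For (iii), Proposition \ref{prop:closing} shows that $h=0$ unless $E=\R^d$. So in Corollary \ref{cor:alt}, either $h_U=0$ or $j=0$. In the second case, \eqref{eq:flatcase} and $\bar c\ge h$ give $\tau\ge k(q-1)$. Thus $D_q(F\mu)\ge\min(D_q(\mu),k)$, and the opposite inequality is trivial. The slicing bound follows from (i).
\end{proof}

\subsection{The self-similar case}

\begin{proof}[Proof of Theorem \ref{thm:ss}]
Use the similarities as letters, and let $\Sigma$ be the full shift. Let $c(\om)=-\log p_{\om_0}$, where $(p_i)$ are the weights of $\mu$. The states $s_n$ lie in $SO(3)$, and strong separation gives (a)--(d). Hence everything in Section \ref{sec:main} up to Proposition \ref{prop:partners} applies. We show that $h_U=0$ for every unsaturated $U$.

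Suppose that $h_U>0$, so that $\dim E\ge1$, and apply Proposition \ref{prop:partners}. Each $g_v$ is a similarity with ratio $e^{O(n)}$. By \eqref{eq:partner} and the norming property, its orthogonal part preserves a certain line up to an error $e^{(C-R)n}$. If $E=\R^3$, this is any fixed line in $U$. Otherwise it is $E$ or $E^\perp$. So the squares of the rotations $O_w^{-1}O_v$, $v\in\V$, are within $e^{(C-R)n}$ of rotations about a common axis.

These matrices have algebraic entries of logarithmic height $O(n)$. For large $R$, Liouville's inequality shows that the squares commute exactly. In a free group, this forces all the $O_w^{-1}O_v$ into one cyclic subgroup. Such a subgroup has $O(n)$ elements of length at most $2n$, whereas $|\V|$ is exponentially large. This is a contradiction.

The proof of Corollary \ref{cor:alt} now shows that for every $k$-dimensional $U$, either $h_U=0$ or $h_U=h-k\chi$. By \eqref{eq:var} and Lemma \ref{lem:compare},
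\[
\tau(F\mu,q)\ge\min\big(\tau(\mu,q),\,k(q-1)\big)
\]
for every $k$-projection. This gives the first claim. The second follows as in Theorem \ref{thm:alg}(i), using the natural self-similar measure, which is Ahlfors regular.
\end{proof}

\section{Examples and applications}\label{sec:ex}

\subsection{Groups with no exceptional spheres}

The fundamental group of the Weeks manifold is an arithmetic lattice in $\mathrm{PSL}_2(\mathbb C)$. It contains no purely hyperbolic elements, and hence no non-elementary subgroup that preserves a circle \cite[Section 5.3]{MR}. Theorem \ref{thm:alg}(iii) therefore applies to all its non-elementary convex cocompact subgroups of infinite index. These include its Schottky subgroups and the quasi-Fuchsian subgroups of Kahn and Markovic \cite{KM}.

For each of these groups, every $C^1$ curve meets $\Lambda$ in dimension at most $(\delta-1)_+$. Every orthogonal projection of the Patterson--Sullivan measure to a line has $L^q$ dimension $\min(\delta,1)$ for all $q>1$.

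\subsection{The exceptional terms do occur}

Start with a Fuchsian Schottky group $\Gamma_0$ that preserves a line, and let $\delta_0=\delta(\Gamma_0)\in(0,1)$. Add a loxodromic generator that does not preserve the line, with isometric circles so small that the resulting Schottky group has $\delta<1$. Let $F$ be the projection along the line. The last part of the proof of Theorem \ref{thm:main} gives $\tau(F\mu,q)\le q(\delta-\delta_0)$ for the Patterson--Sullivan measure. So $D_q(F\mu)<\delta$ whenever $q>\delta/\delta_0$. Thus some restriction on $q$ is needed in Corollary \ref{cor:dense}.

\subsection{Self-similar measures}

The rotations by $\arccos(1/3)$ about two perpendicular axes freely generate a free group. This group has free subgroups of every finite rank. So Theorem \ref{thm:ss} provides explicit examples with any number of maps, and with any ratios and translations that give strong separation.

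Density of the rotations does not suffice. Take three maps of ratio $r$ whose rotations generate a dense subgroup of $SO(3)$. Suppose that the first two rotate about one axis and have their fixed points on it. The projection along this axis puts mass at least $(p_1+p_2)^n$ in a ball of radius $O(r^n)$. If $p_1=p_2$ and $p_3$ is small, its $L^q$ dimension, for a fixed $q>1$, is close to zero. Meanwhile $D_q(\mu)$ is close to $\log2/\log(1/r)$. This contrasts with Hausdorff dimension, which is preserved in every direction by \cite{HS}.

\end{document}
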